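\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,enumerate,fullpage}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\C{\mathbb{C}}
\newcommand\ep{\mathrm{ep}}
\newcommand\spin{\mathrm{spin}}
\newcommand\Tr{\operatorname{Tr}}
\newcommand\tr{\operatorname{tr}}
\newcommand\Ind{\operatorname{Ind}}
\newcommand\dv{\operatorname{div}}
\newcommand\cW{\mathcal W}
\newcommand\cS{\mathcal S}
\newcommand\cB{\mathcal B}
\newcommand\cF{\mathcal F}
\newcommand\cT{\mathcal T}
\newcommand\fM{\mathfrak M}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

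\title[Positive scalar curvature and end-periodic rho invariants]
{Positive scalar curvature and the vanishing\\ of end-periodic rho invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the end-periodic rho invariant of a closed even dimensional spin manifold with positive scalar curvature. It is always rational, and it is zero when the representations factor through a torsion-free group. No form of the Baum-Connes conjecture is assumed, and there is no condition on the curvature of a hypersurface. The same vanishing holds for the Atiyah-Patodi-Singer and Cheeger-Gromov rho invariants in odd dimensions. In even dimensions at least six, we find the exact group-theoretic condition for the end-periodic rho invariant to be non-zero for some metric. We also show that the moduli space of positive scalar curvature metrics has infinitely many components under a condition on the centraliser of one torsion element. The proofs combine an $\ell^1$ index theorem for end-periodic manifolds with the recent solution of the $\ell^1$-Bass conjecture.
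\end{abstract}

\keywords{positive scalar curvature, end-periodic manifolds, delocalised eta invariants, rho invariants, Bass conjecture, moduli spaces of metrics}
\subjclass[2020]{Primary 58J28; Secondary 19K56, 53C21, 58D27.}
\maketitle

\tableofcontents

\section{Introduction}

The eta invariant of Atiyah, Patodi and Singer \cite{APS} measures the spectral asymmetry of a Dirac operator in odd dimensions. Comparing the twists of the operator by two flat bundles of equal rank gives the \emph{rho invariant}. For the spin Dirac operator, this real number is constant along paths of metrics of positive scalar curvature (PSC). Botvinnik and Gilkey \cite{BG} used it to distinguish infinitely many such metrics when the fundamental group is finite.

For torsion-free groups the rho invariant of a PSC metric is expected to vanish. This is known when the maximal Baum-Connes assembly map is an isomorphism; see Keswani \cite{Keswani}, Piazza-Schick \cite{PS1} and Higson-Roe \cite{HR}. That hypothesis fails for every infinite torsion-free group with property (T). Ma, Wang, Xie, Yu and Zhu \cite{MWXYZ2} recently proved that PSC forces the Dirac class to vanish in $KO_*(B\Gamma)$ for every torsion-free $\Gamma$. This determines the rho invariant modulo $\Z$, but not as a real number.

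Mrowka, Ruberman and Saveliev \cite{MRS} introduced an even dimensional counterpart $\rho^\ep$, attached to a closed manifold $X$ with a primitive class $\gamma\in H^1(X;\Z)$. Hallam and Mathai \cite{HM} proved rationality, integrality and vanishing theorems for $\rho^\ep$ by restricting to a hypersurface $Y$ dual to $\gamma$. They require the induced metric on $Y$ to have PSC, and their vanishing theorem also requires the maximal Baum-Connes conjecture. Their theorem on the moduli space $\fM^+(X)$ of PSC metrics assumes that every PSC metric on $Y$ extends to $X$.

The aim of this paper is to dispense with these hypotheses and to find the condition that actually governs $\rho^\ep$. Let $X$ be a closed connected spin manifold of even dimension $n$. Regard $\gamma$ as a homomorphism from $\Gamma=\pi_1(X)$ to $\Z$, write $\Gamma_h$ for the centraliser of $h$, and put
\begin{equation}\label{eq:T}
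\cT_\gamma=\{h\in\Gamma\;:\; h\ne1,\ h\text{ has finite order, and }\gamma(\Gamma_h)\neq0\}.
\end{equation}
We prove that for every PSC metric on $X$, \emph{the invariant $\rho^\ep$ is rational, and it vanishes whenever the two characters agree on $\cT_\gamma$} (Theorem \ref{thm:main}). In particular it vanishes for every torsion-free group. The odd dimensional vanishing conjecture follows as well (Theorem \ref{thm:odd}).

For $n\ge6$ there is a converse. Some PSC metric has $\rho^\ep\ne0$ if and only if the real part (for $n\equiv0 \bmod 4$) or the imaginary part (for $n\equiv2\bmod4$) of the difference of the characters is non-zero somewhere on $\cT_\gamma$ (Theorem \ref{thm:range}). Moreover, $\fM^+(X)$ has infinitely many components as soon as it is non-empty and some $\cT_\gamma$ contains an element $h$, where for $n\equiv2\bmod 4$ we require that $h$ is not conjugate to $h^{-1}$ (Theorem \ref{thm:moduli}).

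In Section \ref{sec:eta} we split $\rho^\ep$ into contributions $\eta_C$ from the conjugacy classes $C$ of $\Gamma$, in the manner of Lott \cite{Lott}. Each is the flux of a divergence-free vector field built from the Green's function. Convergence comes from the classical domination of the spinor heat kernel by the scalar one \cite{HSU}; for related work on PSC and simplicial volume see \cite{MWXYZ1}.

In Section \ref{sec:index} we identify $\eta_C$ with a trace of an index class in $K_0(\ell^1\Gamma)$. The closest earlier result is the $\ell^1$ index theorem of Wang, Xie and Yu \cite{WXY}. It treats cylindrical ends, and it needs the scalar curvature to exceed a constant determined by the growth of $\Gamma$.

In Section \ref{sec:bordism} we enlarge $\Gamma$ so that a multiple of $Y$ bounds, and conclude that $\eta_C=0$ for classes of infinite order. Passing to a homologically trivial overgroup is an idea used for rho invariants by Chang and Weinberger \cite{CW}, and for the Bass conjecture by Berrick, Chatterji and Mislin \cite{BCM}. Section \ref{sec:psc} contains the applications.

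An essential outside ingredient is the $\ell^1$-Bass conjecture, proved for all groups in a recent preprint of OpenAI \cite{OAI}. We quote it as Theorem \ref{thm:bass} and do not reprove it. It enters only through Theorem \ref{thm:support}, on which our vanishing and moduli theorems depend. The index theorem, the rationality of $\rho^\ep$ and the construction of metrics with $\rho^\ep\neq0$ do not depend on it.

\section{Delocalised end-periodic eta invariants}\label{sec:eta}

\subsection{Review of the end-periodic rho invariant}

Throughout, $X$ is a closed spin manifold of even dimension $n$, possibly disconnected, and $g$ is a PSC metric on $X$. We fix a countable group $\Gamma$ and a $\Gamma$-covering $X_\Gamma\to X$, that is, a principal $\Gamma$-bundle. The spinor bundle is $S=S^+\oplus S^-$, with projections $P_\pm$. The Dirac operator $D$ and Clifford multiplication $c$ satisfy $[D,\psi]=c(d\psi)$. We use the same letters on all coverings, and we put $\varepsilon=(-1)^{n/2}$.

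Represent $\gamma\in H^1(X;\Z)$, which need not be primitive, by a smooth map $f:X\to\R/\Z$. Set
\[
\tilde X=\{(x,s)\in X\times\R: f(x)=s \bmod\Z\},\qquad \hat X=\tilde X\times_XX_\Gamma,
\]
and write $f$ also for the real function $s$ on these spaces. Then $\hat X$ is a $\Gamma$-covering of $\tilde X$ and a $(\Gamma\times\Z)$-covering of $X$. The function $f$ on $\hat X$ is $\Gamma$-invariant.

Given $\sigma:\Gamma\to U(N)$, let $D_\sigma$ be the twisted Dirac operator on $X$ and let $D_z=D_\sigma-\ln(z)\,c(df)$. The end-periodic eta invariant of \cite{MRS} is
\begin{equation}\label{eq:MRS}
\eta^\ep(\sigma)=\frac1{\pi i}\int_0^\infty\oint_{|z|=1}\Tr\big(c(df)D_z^+e^{-tD_z^-D_z^+}\big)\frac{dz}z\,dt .
\end{equation}
Since $g$ has PSC, $D_z$ is invertible for $|z|=1$. There are therefore no kernel corrections, and the rho invariant of \cite{HM} for $\sigma_1,\sigma_2:\Gamma\to U(N)$ is
\[
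\rho^\ep(\sigma_1,\sigma_2\,;X,g,\gamma)=\tfrac12\big(\eta^\ep(\sigma_1)-\eta^\ep(\sigma_2)\big).
\]

\subsection{Heat kernel estimates}

Let $M$ be a complete spin manifold of bounded geometry, and fix a small $r>0$. Let $\cW(M)$ be the Fr\'echet space of smooth spinors all of whose covariant derivatives are integrable. Local elliptic regularity gives, for each $j$, constants $A$ and $j'$ such that
\begin{equation}\label{eq:elliptic}
\|u\|_{C^j(B(x,r/8))}\le A\sum_{i\le j'}\|D^iu\|_{L^1(B(x,r/4))}\qquad\text{for all }x\in M.
\end{equation}
Hence $\cW(M)\subset L^2$, and the seminorms $\|D^iu\|_{L^1}$ define the topology of $\cW(M)$. For a kernel $k$, let $|k|_j(x,y)$ denote its $C^j$ norm on $B(x,r/8)\times B(y,r/8)$.

\begin{lemma}\label{lem:heat}
Suppose that $M$ has scalar curvature at least $4\kappa>0$. Let $k_t$ be the kernel of $e^{-tD^2}$.
\begin{enumerate}[(a)]
\item The operator $D^{-1}$ maps $\cW(M)$ continuously to itself.
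\item For every $j$,
\[
\sup_y\int_0^\infty\!\!\int_{d(x,y)\ge r}|k_t|_j(x,y)\,dx\,dt<\infty,
\]
and likewise with the roles of $x$ and $y$ exchanged.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $p_t$ be the scalar heat kernel. The Lichnerowicz formula and Kato's inequality give $|k_t(x,y)|\le e^{-\kappa t}p_t(x,y)$; see \cite{HSU,Gu}. Thus
\begin{equation}\label{eq:kato}
\int_M|k_t(x,y)|\,dx\le e^{-\kappa t}.
\end{equation}
For $u\in\cW(M)$ we have $D^iD^{-1}u=\int_0^\infty e^{-tD^2}D^{i+1}u\,dt$. This has $L^1$ norm at most $\kappa^{-1}\|D^{i+1}u\|_{L^1}$, which proves (a).

Extend $k_t$ by zero to $t\le0$. Where $x\ne y$, it solves the parabolic system $(2\partial_t+D_x^2+D_y^2)k=0$ for all real $t$. For $d(x,y)\ge r$, interior estimates therefore bound $|k_t|_j(x,y)$ by a uniform constant times the integral of $|k|$ over
\[
[t-1,t+1]\times B(x,r/4)\times B(y,r/4).
\]
Integrating in $x$ and $t$ and applying \eqref{eq:kato} proves (b). The exchanged version holds because $k_t(y,x)=k_t(x,y)^*$.
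\end{proof}

\subsection{Definition of the delocalised invariants}

Let $\hat M\to M$ be a $\Gamma$-covering. Choose $r$ so that the injectivity radius of $M$ exceeds $2r$. Then $d(x,hx)>2r$ for all $x\in\hat M$ and $h\neq1$. For a $\Gamma$-invariant kernel $k$ on $\hat M$, an element $h$, and a conjugacy class $C$, put
\[
k^h(x)=h\circ k(h^{-1}x,x)\in\operatorname{End}(S_x),\qquad \tr_Ck=\sum_{h\in C}\tr k^h,\qquad T_C(k)=\int_M\tr_Ck,
\]
whenever these make sense. The function $\tr_Ck$ is $\Gamma$-invariant, so it descends to $M$. We call $k$ \emph{narrow} if it is supported in $\{d(x,y)\le r\}$. In that case $k^h=0$ for $h\ne1$.

We view vector fields as linear functions of covectors $\xi$. The kernels of $Dk$ and $kD$ are $\sum c(e_i)\nabla^x_ik$ and $-\sum(\nabla_i^yk)c(e_i)$, and $h$ commutes with $D$. Hence
\begin{equation}\label{eq:div}
\dv\big(\xi\mapsto\tr(c(\xi)k^h)\big)=\tr\,(Dk-kD)^h .
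\end{equation}
We shall use Gaffney's theorem \cite{Ga}: on a complete manifold, $\int\dv V=0$ if $V$ and $\dv V$ are integrable.

Now take $\hat M=\hat X$ and $M=\tilde X$. The Green's operator
\[
G=D^{-1}P_+=\int_0^\infty D^+e^{-tD^-D^+}dt
\]
is the inverse of $D^-$. The balls $B(h^{-1}x,r/8)$ are disjoint and their volumes are bounded below. So Lemma \ref{lem:heat}(b) gives
\begin{equation}\label{eq:sum}
\sup_x\int_0^\infty\sum_{h\ne1}|k_t|_j(h^{-1}x,x)\,dt<\infty\qquad\text{for every }j.
\end{equation}
For $h\neq1$ and $C\neq\{1\}$ define the vector fields
\[
J^h(\xi)=\tr\big(c(\xi)G^h\big),\qquad J_C=\sum_{h\in C}J^h .
\]
By \eqref{eq:sum}, the series converges with all derivatives. The kernels of $DG$ and $GD$ are supported on the diagonal, so \eqref{eq:div} shows that $\dv J^h=0$. The field $J_C$ is invariant under $\Gamma\times\Z$, and so it is a divergence-free field on $X$.

\begin{definition}
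The \emph{delocalised end-periodic eta invariant} at $C\ne\{1\}$ is
\[
\eta_C(X,g,\gamma)=2\int_XJ_C(df).
\]
\end{definition}

Since $\dv J_C=0$, this does not depend on the choice of $f$. It is additive under disjoint unions, and it changes sign with $\gamma$. By \eqref{eq:sum}, $\sum_C|\eta_C|<\infty$.

\begin{proposition}\label{prop:char}
With $\phi=\tr\sigma_1-\tr\sigma_2$,
\[
\rho^\ep(\sigma_1,\sigma_2\,;X,g,\gamma)=\frac12\sum_{C\ne\{1\}}\phi(C)\,\eta_C(X,g,\gamma).
\]
\end{proposition}

\begin{proof}
For $|z|=1$, multiplication by $z^f$ identifies $D_z$ with the Dirac operator twisted by a representation $(h,m)\mapsto\sigma(h)z^{\pm m}$ of $\Gamma\times\Z$. Its heat kernel is the corresponding weighted sum of translates of the heat kernel of $\hat X$. For fixed $t$ this sum converges absolutely, by the Gaussian estimates. Averaging over $z$ retains the terms with $m=0$, so
\[
\frac1{2\pi i}\oint\Tr\big(c(df)D_z^+e^{-tD_z^-D_z^+}\big)\frac{dz}z
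=\sum_C\tr\sigma(C)\int_X\tr_C\big(c(df)D^+e^{-tD^-D^+}\big).
\]
The identity class cancels in the difference of the two representations. The other terms may be integrated in $t$ one by one, by \eqref{eq:sum}.
\end{proof}

\begin{example}\label{ex:product}
Let $M$ be a closed odd dimensional PSC spin manifold with a $\Gamma$-covering. Take $X=\R/\Z\times M$, with $f$ the projection $\theta$. On $\R\times\hat M$ the heat kernel is a product. The Gaussian factor equals $(4\pi t)^{-1/2}$ on the diagonal of $\R$, and its derivative vanishes there. With the appropriate orientation of $X$, the invariant $\eta_C(X,g,d\theta)$ is therefore Lott's invariant \cite{Lott},
\[
\eta_C(M)=\frac1{\sqrt\pi}\int_0^\infty T_C\big(D_Me^{-tD_M^2}\big)\frac{dt}{\sqrt t}.
\]
By \eqref{eq:sum}, these expressions converge absolutely, jointly in $t$ and $h\ne1$. Summing over translates as in the preceding proof gives the Atiyah-Patodi-Singer and Cheeger-Gromov rho invariants as
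\begin{equation}\label{eq:oddrho}
\rho(\sigma_1,\sigma_2\,;M)=\frac12\sum_{C\ne\{1\}}\phi(C)\eta_C(M),\qquad
\eta_{(2)}(\hat M)-\eta(M)=-\sum_{C\ne\{1\}}\eta_C(M).
\end{equation}
\end{example}

\subsection{Inversion and centralisers}

\begin{lemma}\label{lem:sym}
We have $\eta_{C^{-1}}=\overline{\eta_C}=\varepsilon\,\eta_C$.
\end{lemma}

\begin{proof}
Define $\eta_C^\pm$ using $D^{-1}P_\pm$ in place of $G$, so that $\eta_C^+=\eta_C$. The functional $\tau(k)=\int_X\tr_Ck$ is a trace on the $(\Gamma\times\Z)$-invariant kernels on $\hat X$ with Gaussian decay. Since $f$ is $\Gamma$-invariant, $[e^{-tD^2},f]^h=0$ for $h\in\Gamma$. Duhamel's formula, with $[D^2,f]=Dc(df)+c(df)D$, gives
\[
0=\tau\big([e^{-tD^2},f]\big)=-2t\,\tau\big(c(df)De^{-tD^2}\big).
\]
Dividing by $t$ and integrating, we obtain $\eta_C^++\eta_C^-=0$.

The operator $D^{-1}$ is odd and self-adjoint, so $((D^{-1})^h)^*=(D^{-1})^{h^{-1}}$. Also $c(df)$ is skew-adjoint. Hence $\overline{\eta_C^+}=-\eta^-_{C^{-1}}=\eta^+_{C^{-1}}$.

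Finally, $S$ has a parallel antilinear automorphism commuting with Clifford multiplication, because the complex Clifford algebra has only one irreducible module in even dimensions. This automorphism multiplies the grading operator $i^{n/2}c(e_1)\cdots c(e_n)$ by $\varepsilon$. So $\overline{\eta_C^+}$ equals $\eta_C^+$ if $\varepsilon=1$, and it equals $\eta_C^-=-\eta_C^+$ if $\varepsilon=-1$.
\end{proof}

\begin{lemma}\label{lem:central}
Let $C$ be the class of an element $h\ne1$ of finite order, and let $\gamma$ range over $\operatorname{Hom}(\Gamma,\Z)$. Then $\eta_C(X,g,\gamma)$ is additive in $\gamma$, and it vanishes if $\gamma(\Gamma_h)=0$.
\end{lemma}

\begin{proof}
The map $f$ lifts to a function $F:X_\Gamma\to\R$ with $F(ax)=F(x)+\gamma(a)$. Thus $\hat X$ is a disjoint union of copies of $X_\Gamma$ indexed by $\Z$, and $a\in\Gamma$ shifts the index by $-\gamma(a)$. Elements of finite order preserve each copy. So $J_C$ can be computed from the Green's operator of $X_\Gamma$. It is then independent of $\gamma$, which proves additivity.

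The field $J^h$ descends to $X_h=X_\Gamma/\Gamma_h$. Unfolding the sum over $C$ shows that it is integrable there, and that $\eta_C=2\int_{X_h}J^h(dF)$. If $\gamma(\Gamma_h)=0$, then $F$ descends to a function on $X_h$ with bounded gradient. Gaffney's theorem, applied to $R\tanh(F/R)J^h$, gives
\[
\int_{X_h}\operatorname{sech}^2(F/R)\,J^h(dF)=0 .
\]
Let $R\to\infty$ and use dominated convergence.
\end{proof}

\section{An $\ell^1$ index theorem for end-periodic manifolds}\label{sec:index}

\subsection{Review of the Hattori-Stallings trace}

For a matrix $b$ over $\ell^1\Gamma$, put $T_C(b)=\sum_{h\in C}\tr b(h)$. This is a continuous trace, and it induces a homomorphism $T_C:K_0(\ell^1\Gamma)\to\C$. The following was conjectured in \cite{BCM}.

\begin{theorem}[OpenAI, Theorem 1.1 of \cite{OAI}]\label{thm:bass}
Let $\Gamma$ be any discrete group, and let $e$ be an idempotent matrix over $\ell^1\Gamma$. Then $T_C(e)=0$ for all $C$ outside a finite set of conjugacy classes of elements of finite order.
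\end{theorem}

Let $H$ be a separable Hilbert space. Let $\cB$ be the Banach convolution algebra of summable functions from $\Gamma$ to the trace class operators on $H$. The same formula defines $T_C$ on $\cB$. This algebra is the closure of the increasing union of the closed subalgebras $M_q(\ell^1\Gamma)$. By continuity of $K$-theory, $K_0(\cB)\cong K_0(\ell^1\Gamma)$, compatibly with every $T_C$.

\subsection{Integrable kernels}

Let $\hat M\to M$ be a $\Gamma$-covering of a spin manifold of bounded geometry. Call a $\Gamma$-equivariant operator \emph{admissible} if both it and its formal adjoint are continuous on $\cW(\hat M)$. Examples are $D$ and, under a positive lower bound on scalar curvature, $D^{-1}$. By \eqref{eq:elliptic}, the narrow lift of a compactly supported pseudodifferential operator on $M$ is also admissible.

Let $\cS$ be the space of smooth $\Gamma$-invariant kernels all of whose covariant derivatives are integrable on $(\hat M\times\hat M)/\Gamma$.

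\begin{lemma}\label{lem:kernels}
\begin{enumerate}[(a)]
\item $\cS$ is a two-sided ideal in the algebra of admissible operators.
\item $T_C(Dk)=T_C(kD)$ for $k\in\cS$.
\item There is a fundamental domain $\cF$ such that $k\mapsto(1_\cF\, h\, k\,1_\cF)_{h\in\Gamma}$ is a homomorphism from $\cS$ to the algebra $\cB$ formed with $H=L^2(\cF;S)$. It preserves every $T_C$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the Sobolev embedding, $|k|_j$ is integrable on $(\hat M\times\hat M)/\Gamma$ for all $j$. So $y\mapsto k(\cdot,y)$ is a smooth map into $\cW(\hat M)$. In each seminorm, its derivatives are bounded and are integrable over $M$. It follows that $k$ is continuous on $\cW(\hat M)$, and that $Ak\in\cS$ for admissible $A$. Since $\cS$ is closed under adjoints, (a) follows.

For (b), sum \eqref{eq:div} over $C$ and apply Gaffney's theorem on $M$.

For (c), partition $M$ into Borel cells of diameter less than $r/16$, centred on a uniformly separated net. Let $\cF$ consist of one lift of each cell. For $j$ large, the trace norm of the part of $k$ between two lifted cells is at most a uniform constant times the $C^j$ norm of $k$ near their product. The sum of these bounds over pairs of cells modulo $\Gamma$ is finite, so the map takes values in $\cB$. It is multiplicative because $\sum_aa^{-1}1_\cF\, a=1$. Finally, $\Tr(1_\cF hk1_\cF)=\int_\cF\tr k^h$.
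\end{proof}

\subsection{The index theorem}

Let $Z_\infty$ be a complete spin manifold with a $\Gamma$-covering $\hat Z_\infty$. We say that its end is \emph{modelled on} $(X,g,\gamma)$ if the complement of a compact subset is identified with $\{f>0\}\subset\tilde X$, compatibly with the metrics, spin structures and coverings. Since $X$ may be disconnected, several ends are allowed. Nothing is assumed about the curvature of the compact part.

\begin{theorem}\label{thm:index}
Let $Z_\infty$ have end modelled on $(X,g,\gamma)$. There is a class $\Ind D^-\in K_0(\ell^1\Gamma)$ such that
\[
T_C(\Ind D^-)=\tfrac12\,\eta_C(X,g,\gamma)\qquad\text{for all }C\neq\{1\}.
\]
If $Z_\infty$ has PSC everywhere, then $\eta_C(X,g,\gamma)=0$ for all $C\ne\{1\}$.
\end{theorem}

\begin{proof}
Write $B=D^-$ on $\hat Z_\infty$. Let $w:\R\to[0,1]$ be smooth, with $w(s)=0$ for $s\le s_0$ and $w(s)=1$ for $s\ge s_0+1$. Put $\psi=w\circ f$, extended by zero to $Z_\infty$. We take $s_0$ so large that the $2r$-neighbourhood of the support of $\psi$ lies in the end.

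\emph{The parametrix.} Choose a pseudodifferential parametrix of $D^-$ on $Z_\infty$ with kernel supported within distance $r$ of the diagonal. Let $Q_0$ be its narrow lift. Then
\[
E_+=1-BQ_0,\qquad E_-=1-Q_0B
\]
are smooth and narrow. Let $G$ be the Green's operator of $\hat X$. Near $\operatorname{supp}\psi\times\operatorname{supp}\psi$, the kernel $K=G-Q_0$ satisfies $BK=E_+$ and $KB=E_-$. It is therefore smooth there, by elliptic regularity. Set
\[
Q=Q_0+\psi K\psi=(Q_0-\psi Q_0\psi)+\psi G\psi .
\]
The term in brackets is compactly supported modulo $\Gamma$. So $Q$ is admissible, by Lemma \ref{lem:heat}(a). Using $[B,\psi]=c(d\psi)$, we compute
\begin{equation}\label{eq:R}
\begin{aligned}
R_+&:=1-BQ=(E_+-\psi E_+\psi)-c(d\psi)K\psi,\\
R_-&:=1-QB=(E_--\psi E_-\psi)+\psi Kc(d\psi).
\end{aligned}
\end{equation}
The terms in brackets are smooth, narrow and compactly supported modulo $\Gamma$. In each remaining term, one variable lies in a set that is compact modulo $\Gamma$, and $K=G$ where $d(x,y)>r$. Hence $R_\pm\in\cS$, by Lemma \ref{lem:heat}(b).

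\emph{The index class.} As in \cite{CM}, the relations $BR_-=R_+B$ and $QR_+=R_-Q$ show that
\[
P=\begin{pmatrix}R_-^2&R_-(1+R_-)Q\\ R_+B&1-R_+^2\end{pmatrix}
\]
is an idempotent on sections of $S^-\oplus S^+$. With $e=\operatorname{diag}(0,1)$, the entries of $P-e$ lie in $\cS$. Identify both spaces $L^2(\cF;S^\pm)$ with $H$. Lemma \ref{lem:kernels}(c) then gives a class
\[
\Ind D^-=[P]-[e]\in K_0(\cB)=K_0(\ell^1\Gamma),
\]
whose trace is $T_C(R_-^2)-T_C(R_+^2)$. Now $R_--R_-^2=(QR_+)B$ and $R_+-R_+^2=B(QR_+)$. Lemma \ref{lem:kernels}(b) therefore gives
\begin{equation}\label{eq:calderon}
T_C(\Ind D^-)=T_C(R_-)-T_C(R_+).
\end{equation}

\emph{The flux.} Let $C\ne\{1\}$. The narrow terms in \eqref{eq:R} contribute nothing to \eqref{eq:calderon}. Also $K^h=G^h$ for $h\in C$, and $\psi$ is $\Gamma$-invariant. Thus
\[
T_C(\Ind D^-)=\int_{\tilde X}2\psi\,J_C(d\psi)=\int_X\beta(f)\,J_C(df),\qquad \beta(s)=\sum_{m\in\Z}(w^2)'(s+m).
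\]
The periodic function $\beta$ has mean $1$, so $\beta(f)df-df$ is exact on $X$. Since $\dv J_C=0$, the last integral equals $\frac12\eta_C$.

\emph{The PSC case.} If $Z_\infty$ has PSC, its scalar curvature has a positive lower bound. So $B$ has an admissible inverse, by Lemma \ref{lem:heat}(a). Then $k=B^{-1}-Q=B^{-1}R_+$ lies in $\cS$. We have $R_-=kB$ and $R_+=Bk$, so \eqref{eq:calderon} vanishes by Lemma \ref{lem:kernels}(b).
\end{proof}

\section{Bordism and the support of the delocalised invariants}\label{sec:bordism}

\subsection{Isotopy and surgery}

We use the surgery theorem of Gromov-Lawson \cite{GL} in the following form. Let $X_1$ be obtained from a PSC manifold $X_0$ by surgery on a sphere of codimension at least $3$. Then $X_1$ has a PSC metric that agrees with the given one outside a prescribed tubular neighbourhood $U$ of the sphere. The device of joining two half-coverings in the next proof comes from \cite{MRS}.

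\begin{proposition}\label{prop:invariance}
\begin{enumerate}[(a)]
\item For fixed $\gamma$, the family $(\eta_C(X,g,\gamma))_C$ is a locally constant function of the PSC metric $g$.
\item Let $(X_1,g_1)$ be obtained from $(X_0,g_0)$ by a surgery as above, whose trace is a spin bordism over $B\Gamma$. Then $\eta_C(X_1,g_1,\gamma)=\eta_C(X_0,g_0,\gamma)$ for all $C\ne\{1\}$ and all $\gamma\in\operatorname{Hom}(\Gamma,\Z)$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $g'$ is sufficiently $C^2$-close to $g$, then $(1-\psi)g+\psi g'$ is a PSC metric on $\tilde X$, where $\psi=w\circ f$ as before. Its end is modelled on $(X,g,-\gamma)\amalg(X,g',\gamma)$. So (a) follows from the last assertion of Theorem \ref{thm:index}.

For (b), the trace is $X_0\times[0,1]$ with a handle attached. The union of the handle with $U\times[0,1]$ is contractible. We can therefore represent $\gamma$ on the trace by a map to $\R/\Z$ which is constant on this union and independent of the coordinate in $[0,1]$. Let $f_0,f_1$ be its restrictions to $X_0,X_1$. After a rotation of $\R/\Z$, we may assume that $0$ is a regular value different from this constant. The metrics, spin structures and coverings of $\tilde X_0$ and $\tilde X_1$ then agree near the level $0$. Hence
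\[
\{f_0\le0\}\cup\{f_1\ge0\}
\]
is a PSC manifold with end modelled on $(X_0,g_0,-\gamma)\amalg(X_1,g_1,\gamma)$. Apply Theorem \ref{thm:index} again.
\end{proof}

\subsection{Enlarging the group}

The following is a version of the argument of Baumslag, Dyer and Heller \cite{BDH}; compare \cite{BCM}.

\begin{lemma}\label{lem:group}
For every $d\ge1$, the group $\Gamma$ embeds in a countable group $\Gamma'$ so that:
\begin{enumerate}[(a)]
\item elements of $\Gamma$ that are conjugate in $\Gamma'$ are conjugate in $\Gamma$;
\item the map $H_j(\Gamma;\QQ)\to H_j(\Gamma';\QQ)$ is zero for $1\le j\le d$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the unrestricted wreath product $\Gamma^\Z\rtimes\Z$. Let $i(a)$ be the sequence with entry $a$ in position $0$, and let $\Delta(a)$ have entry $a$ in all positive positions. The other entries are $1$. Let $\Gamma_1$ be the countable subgroup generated by $i(\Gamma)$, $\Delta(\Gamma)$ and the shift.

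Suppose that an element conjugates $i(a)\ne1$ to $i(b)$. Comparing supports shows that it lies in $\Gamma^\Z$, and its entry in position $0$ conjugates $a$ to $b$. So $i:\Gamma\to\Gamma_1$ has property (a).

The images of $i$ and $\Delta$ commute, so $\mu(a,b)=i(a)\Delta(b)$ is a homomorphism. Its restriction to the diagonal is conjugate to $\Delta$ by the shift. Suppose that $\alpha:\Lambda\to\Gamma$ induces zero on rational homology in degrees $1,\dots,j-1$, and let $x\in H_j(\Lambda;\QQ)$. By the K\"unneth formula, $(\alpha,\alpha)_*x=\alpha_*x\otimes1+1\otimes\alpha_*x$. Applying $\mu_*$ gives
\[
\Delta_*\alpha_*x=i_*\alpha_*x+\Delta_*\alpha_*x .
\]
Thus $i\circ\alpha$ induces zero in degrees $1,\dots,j$. Starting from the identity of $\Gamma$ and iterating the construction $d$ times proves the lemma.
\end{proof}

\subsection{The support theorem}

\begin{theorem}\label{thm:support}
Let $(X,g)$ be a closed even dimensional PSC spin manifold with a $\Gamma$-covering, and let $\gamma\in H^1(X;\Z)$. Then $\eta_C(X,g,\gamma)$ is non-zero for only finitely many classes $C\neq\{1\}$, and all of these consist of elements of finite order.
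\end{theorem}

\begin{proof}
Take $\Gamma'$ from Lemma \ref{lem:group} with $d=n-1$, and give $X$ the induced $\Gamma'$-covering. The new $\hat X$ is a disjoint union of copies of the old one. So if $C'$ is the class of $\Gamma'$ containing $C$, then $\eta_{C'}=\eta_C$, because $C'\cap\Gamma=C$.

We may assume that $0$ is a regular value of $f$. Let $Y=f^{-1}(0)$, regarded as the spin boundary of $\{f\le0\}\subset\tilde X$. There is a natural isomorphism
\[
\Omega_{n-1}^\spin(B\Gamma)\otimes\QQ\cong\bigoplus_jH_{n-1-4j}(\Gamma;\QQ)\otimes\Omega^\spin_{4j},
\]
and all the homological degrees here are odd. So the class of $Y$ becomes torsion in $\Omega^\spin_{n-1}(B\Gamma')$. That is, for some $m\ge1$, the union of $m$ copies of $Y$ bounds a compact spin manifold $Z$ over $B\Gamma'$.

Attach $m$ copies of $\{f\ge0\}$ to $Z$, and extend the metric over $Z$ in any way. Theorem \ref{thm:index} gives a class in $K_0(\ell^1\Gamma')$ with
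\[
T_{C'}(\Ind D^-)=\tfrac m2\,\eta_C(X,g,\gamma)\qquad\text{for all }C\neq\{1\}.
\]
The map $C\mapsto C'$ is injective and preserves the orders of elements. Now apply Theorem \ref{thm:bass} to $\Gamma'$.
\end{proof}

\section{Applications to positive scalar curvature}\label{sec:psc}

\subsection{Results in the literature}

We first record the statements to be improved. The vanishing assertion below is understood for torsion-free groups, as in the odd dimensional theorem of \cite{HR} on which it rests.

\begin{theorem}[Hallam-Mathai, Theorems 6.7--6.9 of \cite{HM}]\label{thm:HM}
Let $(X,g)$ be a closed even dimensional PSC spin manifold with a map to $B\pi$ and a primitive class $\gamma$. Suppose that some hypersurface dual to $\gamma$ has PSC in the induced metric. Then $\rho^\ep(\sigma_1,\sigma_2\,;X,g,\gamma)$ is rational for all $\sigma_1,\sigma_2:\pi\to U(N)$. For torsion-free $\pi$, it is an integer if the maximal assembly map is injective, and it is zero if that map is an isomorphism.
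\end{theorem}

Theorem 6.12 of \cite{HM}, building on Theorem 9.2 of \cite{MRS}, gives infinitely many components of $\fM^+(X)$. It assumes that the dual hypersurface $Y$ has a suitable finite fundamental group, that its classifying map extends over $X$, and that every PSC metric on $Y$ extends to $X$ as a product near $Y$.

Other even dimensional results on PSC bordism classes and moduli spaces are due to Leichtnam-Piazza \cite{LP}, Kazaras-Ruberman-Saveliev \cite{KRS}, B\'arcenas-Zeidler \cite{BZ}, Xie-Yu-Zeidler \cite{XYZ} and Piazza-Schick-Zenobi \cite{PSZ1,PSZ2}. They make global assumptions on the group, such as a product decomposition, hyperbolicity, a growth condition or injectivity of an assembly map. The use of centralisers and of the manifolds $S^1\times L$ below comes from this body of work.

We need two known results to construct metrics.

\begin{theorem}[Botvinnik-Gilkey, proof of Theorem 2.1 of \cite{BG}; see also Section 2 of \cite{PS2}]\label{thm:BG}
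Let $n\ge6$ be even and let $H$ be a finite cyclic group. Let $\phi:H\to\C$ be a non-zero function with $\phi(1)=0$ and $\phi(a^{-1})=\varepsilon\phi(a)$. Then there is a closed PSC spin $(n-1)$-manifold $L$ with an $H$-covering such that $\sum_{a\ne1}\phi(a)\eta_a(L)\ne0$.
\end{theorem}

The group $\Omega^\spin_{n-1}(BH)$ is torsion. After replacing $L$ by a multiple, we may and shall assume that $L$ bounds over $BH$.

\begin{theorem}[Gromov-Lawson \cite{GL}, Rosenberg \cite{Ro2}]\label{thm:GL}
Let $X$ be a closed connected spin manifold of dimension at least $5$, with fundamental group $\Gamma$. If a non-empty manifold $X'$ is spin bordant to $X$ over $B\Gamma$, then $X$ is obtained from $X'$ by surgeries of codimension at least $3$ whose traces are spin bordisms over $B\Gamma$.
\end{theorem}

\subsection{Vanishing and rationality}

From now on $X$ is connected, $\Gamma=\pi_1(X)$, and $X_\Gamma$ is the universal covering. The setting of Theorem \ref{thm:HM} reduces to this one by treating each component separately and pulling the representations back to $\Gamma$. Recall the set $\cT_\gamma$ from \eqref{eq:T}.

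\begin{theorem}\label{thm:main}
Let $X$ be a closed connected spin manifold of even dimension $n$, let $g$ be any PSC metric on $X$, and let $\gamma\in H^1(X;\Z)$ be primitive. For $\sigma_1,\sigma_2:\Gamma\to U(N)$ put $\phi=\tr\sigma_1-\tr\sigma_2$. Then $\rho^\ep(\sigma_1,\sigma_2\,;X,g,\gamma)$ is rational, and
\begin{equation}\label{eq:main}
\rho^\ep(\sigma_1,\sigma_2\,;X,g,\gamma)=\frac14\sum_{C\subset\cT_\gamma}\big(\phi(C)+\varepsilon\phi(C^{-1})\big)\,\eta_C(X,g,\gamma),
\end{equation}
where only finitely many terms are non-zero. In particular, $\rho^\ep=0$ if $\sigma_1$ and $\sigma_2$ factor through a torsion-free group.
\end{theorem}

\begin{proof}
Start from Proposition \ref{prop:char}. Theorem \ref{thm:support} leaves finitely many classes, all of finite order. Lemma \ref{lem:central} removes those outside $\cT_\gamma$, and Lemma \ref{lem:sym} then gives \eqref{eq:main}. A representation that factors through a torsion-free group is trivial on elements of finite order. This proves the last assertion.

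For rationality we follow the method of Weinberger \cite{We} and Higson-Roe \cite{HR}. Let $\Lambda\subset U(N)\times U(N)$ be the image of $(\sigma_1,\sigma_2)$, regarded as a discrete group, and let $u:X\to B\Lambda$ be the induced map. Let $Y$ be any connected hypersurface dual to $\gamma$. By Theorem 3.15 of \cite{HM}, the reduction of $\rho^\ep$ modulo $\Z$ is the value on the Dirac class of $Y$ of a homomorphism $K_1(B\Lambda)\to\R/\Z$. It suffices to show that this class is torsion.

The finitely generated linear group $\Lambda\times\Z$ satisfies the strong Novikov conjecture \cite{GHW}. By \cite{Ro1}, the higher $\widehat A$-genera of $X$ with respect to this group vanish. So for every $a\in H^*(B\Lambda;\QQ)$,
\[
\langle\widehat A(Y)\,u^*a,[Y]\rangle=\langle\gamma\,\widehat A(X)\,u^*a,[X]\rangle=0 .
\]
The Chern character of the Dirac class of $Y$ is therefore zero, and the class is torsion.
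\end{proof}

\begin{remark}
The value of a character on an element of finite order is constant along paths of unitary representations. Hence $\rho^\ep=0$ whenever $\sigma_1$ and $\sigma_2$ lie in the same path component of $\operatorname{Hom}(\Gamma,U(N))$. Compare Theorem 7.1 of \cite{HM}, which uses paths of representations of $\pi_1(Y)$ and assumes that $Y$ has PSC.
\end{remark}

Here is the odd dimensional statement. It removes the Baum-Connes hypothesis from the PSC vanishing theorems of \cite{Keswani,PS1,HR}.

\begin{theorem}\label{thm:odd}
Let $M$ be a closed odd dimensional PSC spin manifold with a $\pi$-covering, where $\pi$ is any countable group. Then Lott's invariants $\eta_C(M)$, $C\ne\{1\}$, converge absolutely. They vanish outside a finite set of classes of elements of finite order. If $\pi$ is torsion-free, then the Cheeger-Gromov rho invariant of the spin Dirac operator is zero, and so is $\rho(\sigma_1,\sigma_2\,;M)$ for all $\sigma_1,\sigma_2:\pi\to U(N)$.
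\end{theorem}

\begin{proof}
Apply Theorem \ref{thm:support} to $S^1\times M$, and use Example \ref{ex:product} and \eqref{eq:oddrho}.
\end{proof}

\subsection{The range of the end-periodic rho invariant}

\begin{proposition}\label{prop:realise}
Let $(X,g)$ be as above, with $n\ge6$. Let $h\in\Gamma$ have finite order, and put $H=\langle h\rangle$. Let $L$ be a closed PSC spin $(n-1)$-manifold with an $H$-covering, which bounds over $BH$. Then for each $b\in\Gamma_h$ there is a PSC metric $g_b$ on $X$ such that
\[
\eta_C(X,g_b,\gamma)=\eta_C(X,g,\gamma)+\gamma(b)\sum_{a\in H\cap C}\eta_a(L)
\]
for all $C\ne\{1\}$ and all $\gamma\in H^1(X;\Z)$.
\end{proposition}

\begin{proof}
The homomorphism $\Z\times H\to\Gamma$, $(m,a)\mapsto b^ma$, gives a map $S^1\times L\to B\Gamma$. This map is null-bordant because $L$ is. By Theorem \ref{thm:GL}, surgeries on $X\amalg(S^1\times L)$ produce a PSC metric $g_b$ on $X$. By Proposition \ref{prop:invariance}(b),
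\[
\eta_C(X,g_b,\gamma)=\eta_C(X,g,\gamma)+\eta_C(S^1\times L,\gamma).
\]

On $S^1\times L$ we may take $f=\gamma(b)\theta$. If $\gamma(b)=0$, the last term vanishes. Otherwise the associated $\Z$-covering consists of $|\gamma(b)|$ copies of $\R\times L$. Over each copy, the $\Gamma$-covering is induced from the $H$-covering of $L$. So $J_C$ is the sum over $a\in H\cap C$ of the fields $J^a$ belonging to the $H$-covering. Since $df=\gamma(b)\,d\theta$, Example \ref{ex:product} gives the formula.
\end{proof}

This shows that the vanishing criterion in Theorem \ref{thm:main} is the best possible.

\begin{theorem}\label{thm:range}
Let $X$ be a closed connected spin manifold of even dimension $n\ge6$ that admits a PSC metric. Let $\gamma$, $\sigma_1$, $\sigma_2$ and $\phi$ be as in Theorem \ref{thm:main}. The following are equivalent:
\begin{enumerate}[(i)]
\item $\rho^\ep(\sigma_1,\sigma_2\,;X,g,\gamma)$ takes infinitely many values as $g$ ranges over the PSC metrics;
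\item $\rho^\ep(\sigma_1,\sigma_2\,;X,g,\gamma)\neq0$ for some PSC metric $g$;
\item there is $h\in\cT_\gamma$ with $\operatorname{Re}\phi(h)\ne0$ if $n\equiv0\bmod4$, or with $\operatorname{Im}\phi(h)\ne0$ if $n\equiv2\bmod4$.
\end{enumerate}
\end{theorem}

\begin{proof}
Since $\phi(h^{-1})=\overline{\phi(h)}$, condition (iii) says that $\phi(h)+\varepsilon\phi(h^{-1})\ne0$ for some $h\in\cT_\gamma$. So (ii) implies (iii) by \eqref{eq:main}. Clearly (i) implies (ii).

Assume (iii). Apply Theorem \ref{thm:BG} to the function $a\mapsto\phi(a)+\varepsilon\phi(a^{-1})$ on $\langle h\rangle$. By Lemma \ref{lem:sym}, the resulting manifold $L$ has $\lambda=\sum_{a\neq1}\phi(a)\eta_a(L)\ne0$. Choose $b\in\Gamma_h$ with $\gamma(b)\ne0$. By Propositions \ref{prop:char} and \ref{prop:realise}, passing from $g$ to $g_{b^k}$ changes $\rho^\ep$ by $\frac12k\gamma(b)\lambda$. This proves (i).
\end{proof}

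\begin{example}
Let $n\ge6$ be even, let $L(p,1)$ be a three dimensional lens space, and let
\[
X=(S^1\times S^{n-1})\,\#\,(S^{n-3}\times L(p,1)).
\]
Then $\Gamma=\Z*\Z/p$, and non-trivial torsion elements have finite centralisers. So $\cT_\gamma$ is empty. Every end-periodic rho invariant of every PSC metric on $X$ vanishes, although $\Gamma$ has torsion and $H^1(X;\Z)\neq0$.
\end{example}

\subsection{Components of the moduli space}

Diffeomorphisms can move both $\gamma$ and the representations, so Theorem \ref{thm:range} does not by itself distinguish points of $\fM^+(X)$. We use instead the divisibility of the homology classes $\gamma\mapsto\eta_C(X,g,\gamma)$. This needs no information about the automorphisms of $\Gamma$.

\begin{theorem}\label{thm:moduli}
Let $X$ be a closed connected spin manifold of even dimension $n\ge6$ that admits a PSC metric. Suppose that $\pi_1(X)$ contains an element $h\ne1$ of finite order whose centraliser has infinite image in $H_1(X;\Z)$. If $n\equiv2\bmod4$, suppose also that $h$ is not conjugate to $h^{-1}$. Then $\fM^+(X)$ has infinitely many connected components.
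\end{theorem}

\begin{proof}
Let $C_0$ be the class of $h$, let $\chi$ be its indicator function, and put $H=\langle h\rangle$. By hypothesis, the function $a\mapsto\chi(a)+\varepsilon\chi(a^{-1})$ is non-zero at $h$. Theorem \ref{thm:BG} and Lemma \ref{lem:sym} give a manifold $L$ with
\[
\lambda=\sum_{a\in H\cap C_0}\eta_a(L)\ne0 .
\]
Fix a $\QQ$-linear map $p:\C\to\QQ$ with $p(\lambda)=1$.

Let $C\neq\{1\}$ be a class of elements of finite order. By Lemma \ref{lem:central}, the map $\gamma\mapsto p(\eta_C(X,g,\gamma))$ is an element
\[
v_C(g)\in\operatorname{Hom}(H^1(X;\Z),\QQ)=H_1(X;\QQ).
\]
For $v$ in this group, let $\delta(v)\ge0$ be the generator of the cyclic group $v(H^1(X;\Z))\subset\QQ$. Theorem \ref{thm:support}, applied to a basis of $H^1(X;\Z)$, shows that $v_C(g)=0$ for all but finitely many $C$. We can therefore define
\[
\nu(g)=\max\,\delta(v_C(g)),
\]
where the maximum is over all such $C$ and over the finitely many orientations and spin structures of $X$.

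The function $\nu$ is locally constant, by Proposition \ref{prop:invariance}(a). A diffeomorphism of $X$ permutes the orientations, the spin structures and the classes $C$, and it acts on $H^1(X;\Z)$ by an automorphism. Since the fields $J_C$ are natural, $\nu$ is invariant under diffeomorphisms. So $\nu$ descends to a locally constant function on $\fM^+(X)$. It remains to show that $\nu$ is unbounded.

Fix $g$ and put $v=v_{C_0}(g)$. Proposition \ref{prop:realise} gives
\[
v_{C_0}(g_{b^k})=v+k[b]\qquad(b\in\Gamma_h,\ k\ge1).
\]
If $v=0$, choose $b$ with $[b]\ne0$ in $H_1(X;\QQ)$. Then $\nu(g_{b^k})\ge k\,\delta([b])\to\infty$.

Suppose that $v\ne0$. By Lemma \ref{lem:central}, $v$ annihilates every $\gamma$ that vanishes on $\Gamma_h$. So $v$ lies in the rational span of the image of $\Gamma_h$. This image is a subgroup, and hence $[b]=mv$ for some $b\in\Gamma_h$ and some integer $m\ge1$. Then $\nu(g_{b^k})\ge(1+km)\,\delta(v)\to\infty$.
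\end{proof}

\begin{remark}
Under the hypotheses of Theorem 6.12 of \cite{HM}, the proof given there shows that condition (i) of Theorem \ref{thm:range} holds. Condition (iii) then supplies an element $h$ as in Theorem \ref{thm:moduli}, so the latter contains that result. It also applies, for $n\equiv0\bmod4$, whenever $\pi_1(X)=(\Z\times H)*_H\Lambda$, with $\Lambda$ an arbitrary finitely presented group and $H\subset\Lambda$ a non-trivial finite subgroup.
\end{remark}

\begin{remark}
Theorem \ref{thm:main} holds in every even dimension, but we do not prove Theorems \ref{thm:range} and \ref{thm:moduli} for $n=4$, where the surgery argument is unavailable. When the hypothesis of Theorem \ref{thm:moduli} fails, Theorem \ref{thm:main} shows that all end-periodic rho invariants of $X$ vanish. We do not determine the number of components of $\fM^+(X)$ in that case.
\end{remark}

\end{document}
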